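\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
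\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{thm}

\title{Singular families over special base orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Campana's isotriviality conjecture, now a theorem of Taji, concerns smooth
families, and so counts every singular fiber as a puncture of the base. We
prove a version for arbitrary fibrations whose generic fiber has a good
minimal model. Each divisor in the base receives a weight between zero and
one, which is read off from the vanishing cycles of the fibers above it. If
the resulting orbifold is special, then the fibration is birationally
isotrivial. For instance, a log canonical degeneration whose local monodromy
has order $m$ has weight at most $1-1/m$, and a nodal $n$-fold has weight at
most $1/n$.

The proof bounds the poles of the Viehweg-Zuo Higgs field by the spectrum of
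the degeneration. These bounds give orbifold differentials only after
averaging over a suitable monomial basis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main result}

\subsection{Introduction}

Campana conjectured that a smooth family of canonically polarized manifolds
over a special quasi-projective manifold is isotrivial, \cite{Cam11}. Jabbusch
and Kebekus proved this for bases of dimension at most three, \cite{JK11}. The
general case is due to Taji, \cite{Taj16}, and rests on the work of
Viehweg-Zuo and Campana-P\u{a}un, \cite{VZ02, CP19}. Following Popa and
Schnell, \cite{PS17}, it has been extended to fibers of general type and to
fibers with a good minimal model, \cite{WW22, Taj23}. Results for base stacks
are found in \cite{CMZ26}.

These theorems remove the whole discriminant from the base. What is left is
seldom special, however mild the singular fibers are. The discriminant cannot
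simply be ignored either: as Kov\'acs and Taji stress in \cite{KT21},
hyperbolicity fails as soon as Gorenstein terminal fibers are admitted. Park
showed that it survives for Whitney equisingular families of maximal variation
with Gorenstein rational singularities, \cite{Par22}.

Specialness, however, is a property of pairs with fractional boundary, the
$\cC$-pairs of \cite{JK11}. One may therefore ask which fractional boundary an
arbitrary fibration puts on its base, and whether Campana's conjecture holds
for that pair. We give such a boundary in terms of vanishing cycles and prove
the conjecture for it, in all dimensions. All varieties are defined over $\C$.

\subsection{Main result}

A \emph{boundary} on a projective manifold $Y$ is a $\Q$-divisor
$\Delta=\sum\delta_PP$ with coefficients in $[0,1]$. By \emph{coordinates
along} a prime divisor $P$ we mean rational functions $y_1,\dots,y_d$ that are
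\'etale coordinates at the generic point of $P$, with $y_1$ a local equation
for $P$. We write $\partial_i$ for the dual vector fields.

\begin{defn}[Divisor of a tensor, special pair]\label{def:special}
Let $\tau=\sum\tau_{i_1\dots i_m}dy_{i_1}\otimes\dots\otimes dy_{i_m}$ be a
non-zero rational tensor on $Y$, written in coordinates along $P$. Set
$$
\ord_P^\Delta(\tau):=\min_{i_1,\dots,i_m}\Bigl(\ord_P\tau_{i_1\dots i_m}
+\delta_P\cdot\#\{k\mid i_k=1\}\Bigr)
$$
and $\Div_\Delta(\tau):=\sum_P\ord_P^\Delta(\tau)\cdot P$. The pair
$(Y,\Delta)$ is \emph{special} if $\kappa(\Div_\Delta\eta)<p$ for all
$p\geq1$ and all non-zero rational $p$-forms $\eta$.
\end{defn}

If the coefficients are of the form $1-1/m$ or $1$, then $\Div_\Delta\eta$
represents the $\cC$-divisor class of the saturated sheaf generated by $\eta$,
and this is the notion of \cite[Sect.~4]{JK11}.

\begin{defn}[Degeneration]\label{def:degeneration}
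A \emph{degeneration} of $n$-folds is a surjective projective morphism
$g:\cX\to C$ to a smooth pointed curve $(C,0)$, where $\cX$ is a variety of
dimension $n+1$ with canonical singularities, and where the fiber $\cX_0$ is
reduced.
\end{defn}

The \emph{exponent} $\alpha(g)$ of a degeneration is the smallest spectral
number of the vanishing cycles of the intersection complex, computed on local
index-one covers of $\cX$. If there are no vanishing cycles, we set
$\alpha(g)=\frac n2+1$. See Definition~\ref{def:exponent} for details. If
$\cX$ is smooth and $\cX_0$ is singular, $\alpha(g)$ is Saito's minimal
exponent of $\cX_0$.

By a \emph{fibration} we mean a surjective morphism $f:X\to Y$ of projective
manifolds with connected fibers, of relative dimension $n\geq1$.

\begin{defn}[Test curve, controlling boundary]\label{def:control}
Let $f:X\to Y$ be a fibration, $P\subset Y$ a prime divisor and $y\in P$. A
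\emph{test curve} through $y$ consists of a morphism $c:(C,0)\to(Y,y)$ that
maps the generic point of $C$ to a point of $Y\setminus P$ over which $f$ is
smooth, and of a degeneration $g:\cX\to C$ whose generic fiber is birational
to that of $X\times_YC$. With $e:=\ord_0c^*P$, its \emph{weight} is
$$
1-\frac{2\,(\alpha(g)-1)}{n\,e}.
$$
A number $\delta\in[0,1]$ is \emph{admissible} for $P$ if $\delta=1$, or if
test curves of weight at most $\delta$ pass through a Zariski dense set of
points of $P$. A boundary $\Delta=\sum\delta_PP$ \emph{controls} $f$ if
$\delta_P$ is admissible for every prime divisor $P\subset Y$.
\end{defn}

\begin{thm}[Campana's conjecture for singular families]\label{thm:main}
Let $f:X\to Y$ be a fibration whose geometric generic fiber has a good minimal
model, and let $\Delta$ be a boundary that controls $f$. If $(Y,\Delta)$ is
special, then $f$ is birationally isotrivial.

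More precisely, if $p:=\Var(f)$ is positive, then there is a rational $p$-form
$\eta$ on $Y$ with $\kappa(\Div_\Delta\eta)\geq p$.
\end{thm}

For $p=\dim Y$ the conclusion is that $K_Y+\Delta$ is big. Nothing is assumed
about $f$ over subsets of codimension two, or about the singularities of
$\Delta$. The following proposition makes the hypothesis explicit. Its first
item alone recovers the isotriviality theorems for smooth families.

\begin{prop}[Admissible coefficients]\label{prop:examples}
Let $f:X\to Y$ be a fibration and $P\subset Y$ a prime divisor.
\begin{enumerate}
\item If $f$ is smooth over the generic point of $P$, then $0$ is admissible.
\item Assume that a Zariski dense set of points of $P$ lies on test curves with
$e=1$ for which $(\cX,\cX_0)$ is log canonical, and for which the
$m^{\rm th}$ power of the monodromy is trivial on the nearby cycles of the
intersection complexes of the local index-one covers of $\cX$. Then $1-1/m$ is
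admissible.
\item If the hypersurface $f^*P\subset X$ has minimal exponent
$1<\alpha<\infty$ over the generic point of $P$, then $(n+2-2\alpha)/n$ is
admissible. If $f^*P$ is singular there with ordinary nodes as transversal
singularities, this number is $1/n$.
\end{enumerate}
\end{prop}

Item~(2) does not ask for potentially good reduction, or for Gorenstein
fibers. It applies to degenerations of smooth surfaces to surfaces with
quotient singularities, see Remark~\ref{rem:surfaces}. In Item~(3) the
monodromy may have infinite order, so that the fractional weight does not come
from any covering of the base.

\begin{cor}\label{cor:nef}
In the setting of Theorem~\ref{thm:main}, if $(Y,\Delta)$ is log canonical and
$-(K_Y+\Delta)$ is nef, then $f$ is birationally isotrivial.
\end{cor}

For example, let $Y=\PP^N$, and assume that all divisors in the discriminant
are nodal in the sense of Item~(3). If their union has degree at most $n(N+1)$
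and multiplicity at most $n$ at every point, then $f$ is birationally
isotrivial. For a normal crossing discriminant, the theorems on smooth
families reach only degree $N+1$.

\begin{rem}[Limits of the result]
The Dwork pencil of Calabi-Yau $n$-folds is not birationally isotrivial. It
has $n+2$ nodal fibers and one further singular fiber. The weight $1/n$ of a
nodal fiber can therefore not be lowered to $1/(n+2)$. We do not claim that
the weights are optimal in general, and a degeneration of exponent one gives
no improvement over a puncture. The questions of Viehweg and Zuo on weak
positivity of the logarithmic cotangent bundle and on arbitrary normal
crossing complements in $\PP^N$, \cite{VZ02}, are not answered here.
\end{rem}

\subsection{Outline of the paper}

Part~\ref{P1} fixes notation and collects material that is essentially known.
Section~\ref{sec:tensors} restates the results of Campana and P\u{a}un in the
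language of Definition~\ref{def:special}. Section~\ref{sec:spectrum}
introduces the spectrum of a degeneration. Section~\ref{sec:norms} recalls how
a root $\omega$ of a pluricanonical form defines a section of a Higgs bundle
$(E,\theta)$. This construction is due to Viehweg and Zuo.

Part~\ref{P2} contains the main estimates. In Section~\ref{sec:poles} we bound
the pole order $q(j)$ of $\theta(\partial_t)^j\omega$ along a degeneration.
Hodge modules were first used for Viehweg's conjecture by Popa and Schnell,
and intersection complexes by Park. That mild singularities affect only the
middle of the Hodge diamond is a theme of \cite{KL20, FL24}. We find that the
pole order grows only while $j$ passes through the spectrum.

To see the remaining difficulty, take a nodal threefold. The bounds for
$j=0,1,2,3$ are then $q(j)=0,0,1,1$, while a differential of order $j$ with
weight $1/3$ may have a pole of order $j/3$. The bound fails for $j=2$, and
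the Higgs field may well stop there. It does hold for every \emph{partial sum}.
In Section~\ref{sec:det} we therefore take the determinant of the whole Higgs
sheaf generated by $\omega$, as one does for Arakelov inequalities over
curves, \cite{MVZ06}. Over a base of higher dimension, a basis of monomials
that is closed under division reduces the computation to partial sums.

Theorem~\ref{thm:main} is proved in Part~\ref{P3}. Following the principle of
\cite{JK11b} that Viehweg-Zuo sheaves come from the moduli space, we descend
the construction to a variety of dimension $\Var(f)$.

\part{TENSORS, SPECTRA AND HODGE NORMS}\label{P1}

\section{Tensors on pairs}\label{sec:tensors}

The number $\ord^\Delta_P(\tau)$ is the least order of vanishing of $\tau$ on
tensor products of the multivalued frame
$y_1^{\delta_P}\partial_1,\partial_2,\dots,\partial_d$. It does not depend on
the coordinates, and does not decrease when $\Delta$ increases.

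\begin{thm}[Campana-P\u{a}un]\label{thm:CP}
Let $Z$ be a projective manifold of dimension $p$, and $\Delta$ a boundary with
simple normal crossing support such that $K_Z+\Delta$ is pseudo-effective. If
$\tau$ is a non-zero rational tensor of order $m\geq1$ and $\lambda:=mp^{m-1}$,
then $\lambda(K_Z+\Delta)-\Div_\Delta\tau$ is pseudo-effective.
\end{thm}
\begin{proof}
Let $\gamma$ be a smooth adapted Galois cover and $\Omega$ the orbifold
cotangent bundle on it. Then $\gamma^*\tau$ is a rational section of
$\Omega^{\otimes m}$ with divisor $\gamma^*\Div_\Delta\tau$. The quotient of
$\Omega^{\otimes m}$ by the saturated sheaf that it generates has determinant
$\gamma^*\bigl(\lambda(K_Z+\Delta)-\Div_\Delta\tau\bigr)$. By
\cite[Thm.~1.3]{CP19}, every quotient of $\Omega^{\otimes m}$ has non-negative
degree on pull-backs of movable classes. Now apply \cite{BDPP13}.
\end{proof}

The following consequences are also in the spirit of \cite[Sect.~7]{CP19}. We
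include the short proof.

\begin{cor}\label{cor:CP}
Let $\Delta$ be a boundary on a projective manifold $Z$ of positive dimension.
\begin{enumerate}
\item If $\Delta$ has simple normal crossing support and $\Div_\Delta\tau$ is
big for some $\tau$, then $K_Z+\Delta$ is big.
\item If $(Z,\Delta)$ is log canonical and $-(K_Z+\Delta)$ is nef, then
$(Z,\Delta)$ is special.
\end{enumerate}
\end{cor}
\begin{proof}
In (1), the order of $\tau$ is positive because a principal divisor is not big.
Choose an ample $\Q$-divisor $A$ with $\Div_\Delta\tau-A$ pseudo-effective.
Suppose that $K_Z+\Delta+sA$ is pseudo-effective for a rational $s\geq0$.
Apply Theorem~\ref{thm:CP} to $\Delta+B$, where $B\sim_\Q sA$ is general with
small coefficients. It shows that $K_Z+\Delta+(s-1/\lambda)A$ is
pseudo-effective. Starting from a large multiple of $1/\lambda$, we arrive at
$s=-1/\lambda$.

In (2), let $A$ be ample, $\varepsilon>0$ rational, and
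$B\sim_\Q\varepsilon A-(K_Z+\Delta)$ general with small coefficients. On a log
resolution of $(Z,\Delta+B)$, take as boundary the strict transform plus the
reduced exceptional divisor. Its log canonical divisor is pseudo-effective.
Applying Theorem~\ref{thm:CP} there and pushing forward, we find that
$\lambda\varepsilon A-\Div_\Delta\eta$ is pseudo-effective for every non-zero
rational form $\eta$ of positive degree. Hence $-\Div_\Delta\eta$ is
pseudo-effective, and $\kappa(\Div_\Delta\eta)\leq0$.
\end{proof}

Corollary~\ref{cor:nef} follows from Theorem~\ref{thm:main} and Item~(2).

\section{The spectrum of a degeneration}\label{sec:spectrum}

\subsection{Definition of the exponent}

We shrink the curve $C$ around $0$ whenever convenient. In particular, $C$ is
affine, with an \'etale coordinate $t$ that vanishes only at $0$.

\begin{notation}[Graded de Rham complexes]\label{not:G}
Let $W=S\times C$ with $S$ smooth. Let $\cU\subset W$ be closed, reduced and
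of pure dimension, with all components dominating $C$. Let $(M,F)$ be the
filtered left $\mathcal D_W$-module underlying the intersection complex Hodge
module of $\cU$. We index $F$ so that $F_0$ is the first non-zero step. Then
$\omega_W\otimes F_0M$ is the direct image of the canonical sheaf of a
resolution of $\cU$, \cite{Sai91}.

Let $V^\gamma M$ be the decreasing $V$-filtration along $t=0$, so that
$t\partial_t-\gamma$ is nilpotent on $\gr_V^\gamma M$. By
\cite[Sect.~3.2]{Sai88},
\begin{align}
\label{eq:t} t&:F_iV^\gamma M\to F_iV^{\gamma+1}M
&&\text{is bijective for }\gamma>-1,\\
\label{eq:dt} \partial_t&:F_i\gr_V^\gamma M\to F_{i+1}\gr_V^{\gamma-1}M
&&\text{is surjective for }\gamma\leq0.
\end{align}
Filter the relative de Rham complex $\DR_{W/C}$ so that $F_i\DR_{W/C}(M)$ ends
with $\omega_{W/C}\otimes F_iM$, placed in degree zero. Set
$$
G_i^\gamma(M):=\gr_i^F\DR_{W/C}(V^\gamma M),\qquad
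\overline G_i^\gamma(M):=\gr_i^F\DR_{W/C}(\gr_V^\gamma M).
$$
These are complexes of coherent $\cO_W$-modules, and
$\overline G_i^\gamma=G_i^\gamma/G_i^{>\gamma}$. The symbol of $t\partial_t$
is an $\cO_W$-linear morphism of complexes
$\vartheta:G_i^\gamma\to G_{i+1}^\gamma$.
\end{notation}

\begin{defn}[Spectrum and exponent]\label{def:exponent}
The \emph{spectrum} of $\cU$ is the finite set
$$
\Sp(\cU):=\bigl\{\,i+\gamma+1\bigm|-1\leq\gamma<0\text{ and }
\overline G_i^\gamma(M)\text{ is not acyclic}\,\bigr\}.
$$
Let $a(\cU)$ be its minimum, with $a(\cU)=\infty$ if it is empty. The
\emph{exponent} $\alpha(g)$ of a degeneration of $n$-folds is the minimum of
$\frac n2+1$ and of the numbers $a(\cU)$, where $\cU$ runs through the
index-one covers of small affine open subsets of $\cX$.
\end{defn}

\begin{obs}\label{obs:a}
For fixed $\gamma$, the first $i$ for which $\overline G_i^\gamma$ is not
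acyclic is the first $i$ with $F_i\gr_V^\gamma M\neq0$. So $a(\cU)$ is \'etale
local and independent of the embedding. Together with \eqref{eq:dt}, this shows
that for any real number $a$,
\begin{equation}\label{eq:a}
a(\cU)\geq a\iff F_iM\subseteq V^{>\gamma}M\text{ whenever }
-1\leq\gamma<0\text{ and }i+\gamma+1<a.
\end{equation}
If $\cU$ is smooth, this is Saito's description of the minimal exponent of the
hypersurface $\{t=0\}$, see \cite{Sai16, MP20}.
\end{obs}

\begin{lem}[Symmetry of the spectrum]\label{lem:symmetry}
If $\dim\cU=n+1$, then $\Sp(\cU)$ is stable under $s\mapsto n+1-s$.
\end{lem}
\begin{proof}
In terms of the usual decreasing Hodge filtration, $\overline G_i^\gamma$ is
$\gr_F^{n-i}\DR$ of an eigenspace of the nearby cycles $\psi M$ if
$-1<\gamma<0$, and $\overline G_i^{-1}$ is $\gr_F^{n+1-i}\DR$ of the unipotent
vanishing cycles $\phi_1M$. The polarization of $M$ identifies the duals of
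$\psi M$ and $\phi_1M$ with $\psi M(n)$ and $\phi_1M(n+1)$, and exchanges the
eigenspaces indexed by $\gamma$ and $-1-\gamma$. Duality of Hodge modules
induces Grothendieck duality on graded de Rham complexes,
\cite[Sects.~2.4 and 5.2]{Sai88}. Hence $\overline G_i^\gamma$ is dual to
$\overline G_{n-i}^{-1-\gamma}$ for $-1<\gamma<0$, and $\overline G_i^{-1}$ is
dual to $\overline G_{n+1-i}^{-1}$.
\end{proof}

In particular, either $\alpha(g)\leq\frac{n+1}2$ or $\alpha(g)=\frac n2+1$.

\subsection{Slices and covers}

\begin{lem}[Transversal slices]\label{lem:slice}
Embed $\cU$ in a manifold, and fix a Whitney stratification of $\cU$ in which
$\{t=0\}$ is a union of strata. If $\cU'$ is the intersection of $\cU$ with a
submanifold that is transversal to all strata, then $a(\cU')\geq a(\cU)$.
\end{lem}
\begin{proof}
The submanifold is non-characteristic for $M$ and for $M[t^{-1}]$. The
restriction of $(M,F)$ is therefore the intersection complex Hodge module of
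$\cU'$, and the $V$-filtration restricts to the $V$-filtration, see
\cite[Sect.~3.5]{Sai88} and \cite{DMST06}. The inclusions in \eqref{eq:a} are
thus preserved.
\end{proof}

The next lemma is a form of the covering trick, cf.~\cite{KV04}. It allows us
to treat degenerations that are not Gorenstein.

\begin{lem}[Making the canonical divisor Cartier]\label{lem:cover}
Let $g:\cX\to C$ be a degeneration of exponent $\alpha$. There is a finite
surjective morphism $\rho:\cX'\to\cX$ from a variety with rational
singularities such that $\rho^*K_{\cX/C}$ is Cartier and
$\Sp(\cX')\subseteq[\alpha,\,n+1-\alpha]$. The interval is empty if
$\alpha=\frac n2+1$.
\end{lem}
\begin{proof}
Write $K=K_{\cX/C}$. Choose $r$ such that $rK$ is Cartier, and a Cartier
divisor $A$ such that $r(A-K)$ is very ample, embedding $\cX$ in $\PP^k$. Let
$x_0,\dots,x_k$ be general homogeneous coordinates. Choose rational functions
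$g_j$ with divisors $\{x_j=0\}-r(A-K)$ and with $g_j/g_0=x_j/x_0$. Let $\cX'$
be the normalization of $\cX$ in the field generated by $r^{\rm th}$ roots of
all $g_j$.

By symmetry it suffices to work over $\{x_0\neq0\}$. There, the root of $g_0$
defines a cover $\cU$ which is \'etale locally an index-one cover. So $\cU$ is
canonical, and $K$ becomes Cartier on it. Consider
$$
\cU':=\{\,u_j^r=x_j/x_0\text{ for }1\leq j\leq k\,\}
\subset\cU\times\mathbb A^k.
$$
By Bertini's theorem, all intersections of the hyperplanes $\{x_j=0\}$ are
transversal to a Whitney stratification of $\cU$ as in Lemma~\ref{lem:slice},
and to a resolution of $\cU$. The base change of this resolution along the
flat morphism $\cU'\to\cU$ is thus a resolution of $\cU'$. It follows that
$\cU'$ is normal with rational singularities, and that over $\{x_0\neq0\}$ the
variety $\cX'$ is one of its components. Moreover, $\cU'$ is a transversal
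slice of $\cU\times\mathbb A^k$, so $a(\cU')\geq a(\cU)$. Conclude by
Lemma~\ref{lem:symmetry}.
\end{proof}

\subsection{Proof of Proposition~\ref*{prop:examples}}

For (1), use curves transversal to $P$ at points over which $f$ is smooth.
There are no vanishing cycles, and the weight is zero.

For (2), make the base change $t=s^m$. The new family is again locally stable,
and its generic fiber has canonical singularities. Its total space is
therefore canonical, \cite[Sect.~2.1]{Kol23}. Index-one covers pull back to
index-one covers, \'etale locally. Their nearby cycles are unchanged, and the
monodromy is now trivial. For an intersection complex, the non-unipotent parts
of nearby and vanishing cycles agree, and $\phi_1$ is the image of the
logarithm of the monodromy on $\psi_1$. So there are no vanishing cycles, and
the new test curve has weight $1-1/m$.

For (3), fix a Whitney stratification of $X$ in which $f^{-1}(P)$ is a union
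of strata. Along the fiber over a general point $y\in P$, these strata map
submersively to $P$. If $C$ is a general curve transversal to $P$ at $y$, then
$f^{-1}(C)$ is smooth and transversal to all strata near that fiber. By
Observation~\ref{obs:a} and Lemma~\ref{lem:slice}, its fiber over $y$ has
minimal exponent at least $\alpha>1$, and is in particular reduced. The weight
is at most $1-2(\alpha-1)/n$. An ordinary node has $\alpha=(n+1)/2$. \qed

\begin{rem}[Surfaces with quotient singularities]\label{rem:surfaces}
Assume that $n=2$, that the general fiber of $g$ is smooth and that $\cX_0$
has quotient singularities. Then $(\cX,\cX_0)$ is plt, and the central fibers
of the index-one covers have Du Val singularities. These are rational homology
manifolds, so the order of the monodromy on the nearby cycles is its order on
the cohomology of the Milnor fibers. There it acts through a Weyl group, and
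Item~(2) applies with a finite number $m$.
\end{rem}

\section{The seminorm associated with a pluricanonical form}\label{sec:norms}

\begin{construction}[cf.~\cite{VZ02}]\label{cons:h}
Consider a projective family over a smooth variety $B$ whose generic fiber is
smooth and geometrically connected of dimension $n$. Let $\sigma$ be a
non-zero $N$-canonical form on the generic fiber. Extract an $N^{\rm th}$ root
of $\sigma$ and resolve singularities. Over a dense open set
$B^\circ\subseteq B$ we obtain a smooth projective family, perhaps with
disconnected fibers, and a holomorphic relative $n$-form $\omega$ with
$\omega^N=\sigma$. We shrink $B^\circ$ so that this description is valid on
each fiber, with $\sigma$ non-zero.

Let $(E=\bigoplus E^{n-j,j},\theta)$ be the Higgs bundle of primitive
cohomology in degree $n$, with its Hodge metric. The operators $\theta(v)$
commute, so $\Sym^\bullet T_{B^\circ}$ acts on $E$. Define a Hermitian
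seminorm on $\Sym^\bullet T_{B^\circ}$ by
$$
h_\sigma(u):=\|\theta(u)\,\omega\|.
$$
It vanishes in degrees larger than $n$, and $h_\sigma(1)^2$ is a constant
multiple of the fiber integral of $|\sigma|^{2/N}$.
\end{construction}

\begin{rem}[Functoriality]\label{rem:functorial}
The classes $\theta(u)\omega$ lie in the variation of Hodge structure
generated by $E^{n,0}$. This is primitive for every polarization, and its
Hodge metric is given by the intersection form. It follows that, over a dense
open set, $h_\sigma$ depends only on the birational class of the generic
fiber, and is multiplied by a constant if $\sigma$ is pulled back to a
generically finite cover of that fiber. It commutes with base change along
morphisms to $B^\circ$. If $\varphi$ is a non-zero rational function on $B$, a
local choice of $\varphi^{1/N}$ shows that
$h_{\varphi\sigma}=|\varphi|^{1/N}h_\sigma$.
\end{rem}

\begin{notation}
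Near a point of a smooth divisor $\{y_1=0\}$, we write $a\lesssim b$ if for
every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that
$a\leq C_\varepsilon|y_1|^{-\varepsilon}b$ off the divisor.
\end{notation}

\begin{lem}[Hodge norms]\label{lem:hodge}
In Construction~\ref{cons:h}, let $P\subset B\setminus B^\circ$ be a prime
divisor with local equation $y_1$.
\begin{enumerate}
\item Each non-zero rational section $u$ of $E^{n-j,j}$ has an \emph{order}
$o\in\Q$ along $P$, such that $|y_1|^o\lesssim\|u\|\lesssim|y_1|^o$ near every
point of a dense Zariski open subset of $P$.
\item If $v$ is a holomorphic vector field tangent to $P$, defined near a
general point of $P$, then the operator norm of $\theta(v)$ is locally bounded.
\item If $\cG\subseteq E$ is a $\theta$-stable subbundle, the induced metric on
$\det\cG$ has semi-negative curvature.
\end{enumerate}
\end{lem}
\begin{proof}
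Item~(1) follows from the norm estimates on Deligne's extension, and Item~(2)
from the distance decreasing property of period maps, \cite{Sch73, CKS86}.
Item~(3) is Simpson's Chern-Weil computation, \cite{Sim88}; see also
\cite{Zuo00}. By Griffiths' formula, the curvature of $\det\cG$ in the
direction $v$ is at most
$\sum_k\bigl(\|\theta(v)e_k\|^2-\|\theta(v)^*e_k\|^2\bigr)$, for an orthonormal
basis $e_k$ of $\cG$. The endomorphism $\theta(v)|_\cG$ has the same
Hilbert-Schmidt norm as its adjoint, which is $\theta(v)^*$ followed by the
projection to $\cG$. So the sum is non-positive.
\end{proof}

\part{FRACTIONAL POLE ORDERS}\label{P2}

\section{The Higgs field along a degeneration}\label{sec:poles}

\subsection{Families over a curve}

\begin{prop}[Pole orders and the spectrum]\label{prop:local}
Let $g:\cX\to C$ be a degeneration of $n$-folds with
$\beta:=\alpha(g)-1\geq0$, and set
\begin{equation}\label{eq:q}
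q(j):=\min\bigl\{\max\{j-\beta,\,0\},\ n-2\beta\bigr\}.
\end{equation}
If $\sigma\in H^0(\cX,NK_{\cX/C})$ is non-zero, then for $0\leq j\leq n$,
$$
h_\sigma\bigl((t\partial_t)^j\bigr)\lesssim|t|^{\,j-q(j)}.
$$
\end{prop}

Here $h_\sigma$ is computed on a resolution of $\cX$. No assumption is made on
the divisor of $\sigma$. The cyclic cover may therefore degenerate much more
badly than $\cX$ does, and the point is that this does not matter.

\begin{proof}
Let $\rho:\cX'\to\cX$ be as in Lemma~\ref{lem:cover}, and let $L$ be the line
bundle of $\rho^*K_{\cX/C}$. We regard $\sigma$ as a section of $L^N$. Embed
$\cX'$ in $W=S\times C$, where $S$ is a product of two projective spaces chosen
so that $L$ comes from a line bundle on $S$, again denoted $L$. Let $M$ be the
intersection complex Hodge module of $\cX'$, and set
$$
H_j^\gamma:=\mathbb H^0\bigl(W,\,G_j^\gamma(M)\otimes L^{-1}\bigr).
$$
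Since $\beta\geq0$, \eqref{eq:a} gives $F_0M\subseteq V^0M$. Since $\cX'$ has
rational singularities, it follows that $G_0^0(M)=\omega_{\cX'/C}$. Pull-back
of forms gives a morphism $L\to\omega_{\cX'/C}$, that is, an element
$\iota\in H_0^0$.

Let $w_j$ be the largest number $\gamma\in[0,j]$ for which $\vartheta^j\iota$
lies in the image of $H_j^\gamma\to H_j^0$. It exists because the
$V$-filtration is discrete and left continuous. We have $w_0=0$ and
$w_{j+1}\geq w_j$.

\medskip
\noindent\emph{Step 1: two rules.} Let $I:=[\beta,\,n-1-\beta]$, and write
$\{w\}$ for the fractional part of $w$. We claim:
\begin{enumerate}
\item[(A)] If $w_j$ is not an integer, then $j-1+\{w_j\}\in I$.
\item[(B)] If $w_j$ is an integer and $j\notin I$, then $w_{j+1}>w_j$.
\end{enumerate}
Put $\gamma:=w_j$. In case (A), \eqref{eq:t} gives
$\overline G_j^\gamma\cong\overline G_j^{\{\gamma\}-1}$. If this complex were
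acyclic, $H_j^{>\gamma}\to H_j^\gamma$ would be bijective, against the
maximality of $\gamma<j$. So $j+\{\gamma\}\in\Sp(\cX')\subseteq I+1$.

In case (B), multiplication by $t^\gamma$ commutes with $\vartheta$. It
identifies $\vartheta:\overline G_j^\gamma\to\overline G_{j+1}^\gamma$ with
the composition
$$
\overline G_j^0\xrightarrow{\ \partial_t\ }\overline G_{j+1}^{-1}
\xrightarrow{\ t\ }\overline G_{j+1}^0.
$$
The complex in the middle is acyclic, because $j+1\notin\Sp(\cX')$. Hence
$\vartheta$ maps $H_j^\gamma$ into the image of $H_{j+1}^{>\gamma}$.

\medskip
\noindent\emph{Step 2: the inequality $w_j\geq j-q(j)$.} If $\beta=n/2$, then
$I$ is empty. By (A) and (B), the $w_j$ are strictly increasing integers, so
that $w_j=j$. Otherwise we have $\beta\leq n-1-\beta$, and we argue as
follows.

First, $w_j\geq\min\{j,\beta\}$ by induction on $j$. Indeed, for $j\geq\beta$
the inductive step is monotonicity. For $j<\beta$ we have $w_j=j$, so (B)
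gives $j<w_{j+1}\leq j+1$. If $w_{j+1}<j+1$, then (A) gives
$w_{j+1}=j+\{w_{j+1}\}\geq\beta$. This proves the desired inequality for
$j\leq k:=\lfloor n-\beta\rfloor$.

We have $k>n-1-\beta\geq\beta$. By (A), the number $w_j$ is an integer for
$j>k$. With (B) it follows that $w_{j+1}\geq\lfloor w_j\rfloor+1$ for all
$j\geq k$. Moreover $w_k\geq\beta$, and (A) gives $\{w_k\}\leq n-\beta-k$. For
$j>k$ we obtain
$$
w_j\geq\lfloor w_k\rfloor+j-k\geq\beta-(n-\beta-k)+j-k=j-(n-2\beta)=j-q(j).
$$

\medskip
\noindent\emph{Step 3: passage to the cyclic cover.} Let $\pi:W'\to W$ be the
total space of $L$, and $x$ the tautological section of $\pi^*L$. Let $M'$ be
the intersection complex Hodge module of
$\cZ:=\{x^N=\sigma\}\subset\pi^{-1}(\cX')$. As $\cZ\to\cX'$ is finite and
surjective, $\pi_+M'$ is a Hodge module that contains $M$ as a direct summand.
Let $\cH$ be the degree zero direct image of $M'$ on $C$.

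Direct images under morphisms that are projective on the support are strict
for the pair of filtrations $(F,V)$, and $V$ induces the $V$-filtration on the
direct image, \cite[Prop.~3.3.17 and Thm.~5.3.1]{Sai88}. Hence
$$
R\pi_*G_j^\gamma(M')\cong G_j^\gamma(\pi_+M')\quad\text{and}\quad
\mathbb H^0\bigl(W',G_j^\gamma(M')\bigr)=H^0\bigl(C,\gr_j^FV^\gamma\cH\bigr).
$$
We obtain maps
$$
H_j^\gamma\longrightarrow
\mathbb H^0\bigl(W',\,G_j^\gamma(M')\otimes\pi^*L^{-1}\bigr)
\xrightarrow{\ \cdot\,x\ }H^0\bigl(C,\gr_j^FV^\gamma\cH\bigr).
$$
They are compatible with change of $\gamma$. They also commute with
$\vartheta$, which is $\cO_{W'}$-linear on the complexes $G_j^\gamma(M')$.

Over a punctured neighborhood of $0$, the module $\cH$ is a direct summand of
the variation of Hodge structure on the $n^{\rm th}$ cohomology of the fibers
of a resolution of $\cZ$. It contains all holomorphic $n$-forms, and
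$\vartheta$ acts on it as $\theta(t\partial_t)$. The image of $\iota$ is the
root $\omega$ of $\sigma$, up to a non-zero constant. So
$\theta(t\partial_t)^j\omega$ is the class of a section of $F_jV^{w_j}\cH$.
The lattice $V^{w_j}\cH$ is Deligne's extension with residues at least $w_j$,
and its sections have Hodge norm $\lesssim|t|^{w_j}$, \cite{Sch73}. Step~2 and
Remark~\ref{rem:functorial} finish the proof.
\end{proof}

The bound $q(j)\leq(1-2\beta/n)j$ is false in general. It holds on average.

\begin{lem}[Partial sums]\label{lem:sums}
For $0\leq\beta\leq n/2$ and $0\leq m\leq n$, the function \eqref{eq:q}
satisfies
$$
\sum_{j=0}^m\bigl(j-q(j)\bigr)\geq\frac{2\beta}n\sum_{j=0}^mj.
$$
\end{lem}
\begin{proof}
Set $D(j):=(1-2\beta/n)j-q(j)$. On the real interval $[0,n/2]$, the function
$D$ is concave and vanishes at both ends, so it is non-negative. From
$q(n-j)=n-2\beta-q(j)$ we get $D(n-j)=-D(j)$. In $\sum_{j\leq m}D(j)$, every
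term with $j>n/2$ thus cancels against an earlier one, and the remaining terms
are non-negative.
\end{proof}

\subsection{Families over a base of any dimension}

\begin{cor}\label{cor:divisor}
Let $f:X\to Y$ be a fibration, $\sigma$ a non-zero $N$-canonical form on its
generic fiber, and $\delta<1$ an admissible number for $P$. Let $o$ be the
order of $\omega$ along $P$. There are numbers $b_0,\dots,b_n$ with
$$
\sum_{j=0}^mb_j\geq(1-\delta)\sum_{j=0}^mj\qquad\text{for }0\leq m\leq n,
$$
and a dense Zariski open subset $P^\circ\subseteq P$, such that
$h_\sigma(v^j)\lesssim|y_1|^{\,o+b_j}$ for every holomorphic vector field $v$
near a point of $P^\circ$ that vanishes along $P$.
\end{cor}
\begin{proof}
Choose $Y^\circ$ as in Construction~\ref{cons:h}, disjoint from $P$. Fix
coordinates along $P$ and set $v_1:=y_1\partial_1$. Let $o_j$ be the order of
the rational section $\theta(v_1)^j\omega$, with $o_j=\infty$ if it is zero.
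Choose $P^\circ$ so that near its points the coordinates are \'etale,
$Y\setminus Y^\circ=P=\{y_1=0\}$, and the estimates of Lemma~\ref{lem:hodge}
hold for these finitely many sections.

There is a test curve $(c,g)$ of weight at most $\delta$ through a point of
$P^\circ$. For $\beta:=\alpha(g)-1$ this means $2\beta/(ne)\geq1-\delta>0$.
Set $b_j:=(j-q(j))/e$. The inequality for partial sums is then
Lemma~\ref{lem:sums}.

After shrinking $C$, the form $c^*\sigma$ is a section of $NK_{\cX/C}$ over
$C\setminus\{0\}$. Since $\cX_0$ is reduced, we can write
$c^*\sigma=t^k\sigma_0$, where $\sigma_0$ is regular on $\cX$ and does not
vanish along some component of $\cX_0$. Integrating near a general point of
that component, we see that $h_{\sigma_0}(1)$ is bounded below by a positive
constant. So $|t|^{k/N}\lesssim h_{c^*\sigma}(1)\lesssim|t|^{eo}$, and
$k/N\geq eo$. Proposition~\ref{prop:local} and Remark~\ref{rem:functorial}
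give
$$
\bigl\|\theta\bigl(dc(t\partial_t)\bigr)^i\omega\bigr\|
\lesssim|t|^{\,eo+i-q(i)}.
$$
Along $c$ we have $dc(t\partial_t)=\varphi\,v_1+t\,v'$, where $\varphi(0)=e$
and where $v'$ is a holomorphic combination of $\partial_2,\dots,\partial_d$.
The operator $\theta(v')$ is bounded. Expanding $v_1^j$ and using that $q$ is
non-decreasing, we find
$$
\bigl\|\theta(v_1)^j\omega\bigr\|\circ c
\lesssim\sum_{i\leq j}|t|^{j-i}\,|t|^{\,eo+i-q(i)}
\lesssim|t|^{\,eo+j-q(j)}.
$$
Comparison with the lower bound in Lemma~\ref{lem:hodge}(1) shows that
$o_j\geq o+b_j$. This proves the estimate for $v_1$ near every point of
$P^\circ$.

Any vector field that vanishes along $P$ can be written as
$\varphi\,v_1+y_1v'$, with $\varphi$ holomorphic and $v'$ tangent to $P$. Since
$b_j-b_i\leq j-i$ for $i\leq j$, the same expansion proves the estimate in
general.
\end{proof}

\section{From pole orders to orbifold tensors}\label{sec:det}

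\begin{prop}\label{prop:det}
Let $Z$ be a projective manifold of dimension $p$, with a boundary
$\Delta_Z=\sum\delta_QQ$ and a $\Q$-divisor $A=\sum a_QQ$. Let $h$ be a
seminorm on $\Sym^\bullet T_Z$ over a dense Zariski open set $Z^\circ$, whose
pull-back to a finite \'etale cover is of the form $h_\sigma$ for a family of
$n$-folds.

Assume that for every prime divisor $Q$ there are coordinates $z_1,\dots,z_p$
along $Q$ and numbers $b_0,\dots,b_n$ such that
\begin{align}
\label{eq:hyp1}
\sum_{j=0}^mb_j&\geq(1-\delta_Q)\sum_{j=0}^mj&&\text{for }0\leq m\leq n,\\
\label{eq:hyp2}
h\bigl((z_1\partial_1)^j\cdot u\bigr)&\lesssim|z_1|^{\,a_Q+b_j}
&&\text{for }0\leq j\leq n,
\end{align}
the latter for all monomials $u$ in $\partial_2,\dots,\partial_p$ and near all
points of a dense Zariski open subset of $Q$. Then there are a non-zero
rational tensor $\tau$ and an integer $r\geq1$ such that
$\Div_{\Delta_Z}\tau-rA$ is pseudo-effective.
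\end{prop}
\begin{proof}
The null space of $h$ is a graded ideal. It is algebraic, because this is so
on the cover. After shrinking $Z^\circ$, the quotient
$\cG=\bigoplus_{i=0}^n\cG_i$ of $\Sym^\bullet T_Z$ by this ideal is an
algebraic vector bundle, of rank $r\geq1$, on which $h$ is a metric. On the
cover it is the Higgs subbundle generated by $\omega$.

Choose a non-zero rational section $\tau$ of $\det\cG^\vee$, with dual section
$\tau^\vee$ of $\det\cG$. The bundle $\det\cG=\bigotimes_i\det\cG_i$ is
naturally a quotient of a tensor power of $T_Z$, so $\tau$ is a rational
tensor. Set $D:=\Div_{\Delta_Z}\tau-rA$. Shrink $Z^\circ$ so that it misses
the support of $D$ and so that $\tau$ is a frame there. By
Lemma~\ref{lem:hodge}(3), the function $\Psi:=\log\|\tau^\vee\|$ is
plurisubharmonic on $Z^\circ$. We estimate it along a prime divisor $Q$.

\medskip
\noindent\emph{Step 1: a basis closed under division.} Adjoin a root of $z_1$
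to $\C(Z)$ so that $z_1^{\delta_Q}$ is defined, and let $R$ be the valuation
ring of the unique extension of $\ord_Q$. Set
$\xi_1:=z_1^{\delta_Q}\partial_1$ and $\xi_i:=\partial_i$ for $i\geq2$. The
image $\Lambda$ of $R[\xi_1,\dots,\xi_p]$ in the generic fiber of $\cG$, with
scalars extended, is a graded $R$-algebra, free of rank $r$.

Its reduction modulo the maximal ideal is a quotient of a polynomial ring. The
monomials outside an initial ideal form a basis $\mathcal B$ of this quotient,
and every divisor of a monomial in $\mathcal B$ lies in $\mathcal B$. By
Nakayama's lemma, $\mathcal B$ is an $R$-basis of $\Lambda$. Every value of
$\tau$ on a tensor product of the $\xi_i$ is therefore an $R$-multiple of
$\tau(\wedge\mathcal B)$, which is itself such a value. In other words,
$$
\ord_Q\tau(\wedge\mathcal B)=\ord_Q^{\Delta_Z}\tau=:d_Q.
$$

\medskip
\noindent\emph{Step 2: the estimate.} The set $\mathcal B$ is a disjoint union
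of strings $u,\ \xi_1u,\ \dots,\ \xi_1^mu$, where $u$ is a monomial in
$\partial_2,\dots,\partial_p$ and where $m\leq n$ depends on $u$. By
\eqref{eq:hyp2},
$$
h(\xi_1^ju)\lesssim|z_1|^{\,a_Q+b_j-(1-\delta_Q)j}.
$$
By \eqref{eq:hyp1}, the product of these norms over a string is
$\lesssim|z_1|^{(m+1)a_Q}$. Hadamard's inequality now gives
$\|\wedge\mathcal B\|\lesssim|z_1|^{ra_Q}$. Since
$\wedge\mathcal B=\tau(\wedge\mathcal B)\cdot\tau^\vee$, we conclude that
\begin{equation}\label{eq:tauest}
\|\tau^\vee\|\cdot|z_1|^{\,d_Q-ra_Q}\lesssim1
\end{equation}
near all points of a dense Zariski open subset of $Q$.

\medskip
\noindent\emph{Step 3: extension.} Let $\varphi_D$ be a local potential of the
current of integration $[D]$. The function $\Psi+\varphi_D$ is
plurisubharmonic on $Z^\circ$. Near a general point of a divisor
$Q\subset Z\setminus Z^\circ$, \eqref{eq:tauest} shows that
$\Psi+\varphi_D+\varepsilon\log|z_1|$ is bounded above for all
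$\varepsilon>0$. Apply the maximum principle on discs transversal to $Q$, and
let $\varepsilon\to0$. It follows that $\Psi+\varphi_D$ is locally bounded
above. It therefore extends as a plurisubharmonic function across the general
points of all such $Q$, and then across the remaining set of codimension at
least two. The current $[D]+dd^c\Psi$ is positive, and $D$ is
pseudo-effective.
\end{proof}

\part{PROOF OF CAMPANA'S CONJECTURE FOR SINGULAR FAMILIES}\label{P3}

\section{Setup for the proof of Theorem~\ref*{thm:main}}\label{sec:setup}

\begin{assumption}
From now on, $f:X\to Y$ and $\Delta=\sum\delta_PP$ are as in
Theorem~\ref{thm:main}, and $p=\Var(f)$ is positive. We write $k:=\C(Y)$, fix
an algebraic closure $\bar k$ with Galois group $\Gamma$, and denote the
generic fiber of $f$ by $F$.
\end{assumption}

\subsection{Factorization of the moduli map}

There is a unique minimal algebraically closed field $\ell$ with
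$\C\subseteq\ell\subseteq\bar k$ over which $F_{\bar k}$ is birationally
defined, \cite[Thm.~7.2]{Kaw85}. Its transcendence degree is $p$. Fix a smooth
projective $\ell$-variety $F_0$ and a birational map
$\phi:F_{\bar k}\dashrightarrow(F_0)_{\bar k}$.

By uniqueness, $\ell$ is stable under $\Gamma$. Every element of $\ell$ has a
finite orbit, so $\ell$ is algebraic over $K:=\ell\cap k$. The field $K$ is
algebraically closed in $k$. A smooth projective model $Z$ of $K$ thus has
dimension $p$, and comes with a dominant rational map
$\pi:Y\dashrightarrow Z$ whose general fiber is irreducible.

\subsection{The boundary on $Z$}

For a prime divisor $P\subset Y$, the restriction of $\ord_P$ to $K$ is either
trivial or a multiple of a divisorial valuation. Only finitely many $P$ are
mapped to sets of codimension at least two. After blowing up $Z$, we may
assume that there are none, \cite[Lem.~2.45]{KM98}. If $P$ dominates a prime
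divisor $Q\subset Z$, let $\mu_P$ be its multiplicity in $\pi^*Q$.

\begin{defn}[{Orbifold base, cf.~\cite{Cam11} and \cite[Sect.~5]{JK11}}]
Define $\Delta_Z=\sum\delta_QQ$ by
\begin{equation}\label{eq:base}
1-\delta_Q:=\max\Bigl\{\frac{1-\delta_P}{\mu_P}\Bigm|
P\text{ dominates }Q\Bigr\},
\end{equation}
with $\delta_Q:=1$ if no prime divisor of $Y$ dominates $Q$.
\end{defn}

Almost all $\delta_Q$ vanish. Under further blow-ups of $Z$, the exceptional
divisors receive coefficient one. We may therefore assume that $\Delta_Z$ has
simple normal crossing support.

\section{A pluricanonical form that comes from $Z$}\label{sec:form}

Use $\phi$ to regard the canonical ring $R(F_0)$ as an $\ell$-subalgebra of
$R(F)\otimes_k\bar k$.

\begin{lem}\label{lem:stable}
The subalgebra $R(F_0)$ is stable under $\Gamma$.
\end{lem}
\begin{proof}
A conjugate of $R(F_0)$ is the subalgebra defined by the conjugates of $F_0$
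and $\phi$, and the conjugate $F_1$ of $F_0$ is again an $\ell$-variety. It
suffices to see that any birational map
$(F_0)_{\bar k}\dashrightarrow(F_1)_{\bar k}$ induces an isomorphism on
$N$-canonical forms which is defined over $\ell$. Spread the map out over an
irreducible $\ell$-variety $T$. We obtain a morphism from $T$ to the variety
of isomorphisms $H^0(NK_{F_1})\to H^0(NK_{F_0})$. Any two of its values differ
by the action of a birational automorphism of $F_0$. Pluricanonical
representations have finite image, \cite[Thm.~14.10]{Uen75}, so the morphism
is constant.
\end{proof}

\begin{prop}\label{prop:descent}
There are a non-zero pluricanonical form $\sigma$ on $F$, an ample
$\Q$-divisor $A=\sum a_QQ$ on $Z$, and a seminorm $h$ on $\Sym^\bullet T_Z$
over a dense Zariski open set, with the following properties.
\begin{enumerate}
\item Over a dense Zariski open subset of $Y$, we have $h_\sigma=\pi^*h$.
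\item On a finite \'etale cover, $h$ is the seminorm associated with a
pluricanonical form on a family of $n$-folds.
\item For every prime divisor $Q$, we have $h(1)\lesssim|z_1|^{a_Q}$ near all
points of a dense Zariski open subset of $Q$.
\end{enumerate}
\end{prop}
\begin{proof}
The variety $F_0$ is the geometric generic fiber of a fibration
$f':X'\to Z'$, where $Z'\to Z$ is a generically finite morphism. After a
further covering we may assume that $f'$ is semistable in codimension one,
\cite[Sect.~6]{Vie83a}. The variation of $f'$ is maximal. By
\cite[Thm.~1.1]{Kaw85} and \cite[Thm.~3.5]{Vie83b}, the sheaf
$f'_*\omega_{X'/Z'}^\nu$ is big for some $\nu$.

Let $H$ be an effective ample divisor on $Z$, with pull-back $H'$ on $Z'$. A
suitable reflexive symmetric power of $f'_*\omega_{X'/Z'}^\nu$, twisted by
$\cO(-H')$, is generically generated. Multiplying forms, we obtain a number
$N_1$ and a non-zero section $\sigma_1$ of
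$f'_*\omega_{X'/Z'}^{N_1}\otimes\cO(-H')$ outside a set of codimension two.
In a semistable family, the fiber integral of $|\sigma_0|^{2/N_1}$ grows at
most like a power of the logarithm for any regular relative $N_1$-canonical
form $\sigma_0$. Setting $A:=H/N_1$, we therefore have
\begin{equation}\label{eq:sigma1}
h_{\sigma_1}(1)\lesssim|z_1|^{a_Q}
\end{equation}
near every point of $Z'$ that lies over a general point of a prime divisor
$Q\subset Z$.

Let $\sigma_1,\dots,\sigma_s$ be the conjugates of $\sigma_1\in R(F_0)$ under
$\Gamma$, and let $\sigma$ be their product, of degree $N=sN_1$. Being
invariant, $\sigma$ lies in $R(F)$. By Lemma~\ref{lem:stable} it also lies in
$R(F_0)$. It thus defines a seminorm $h_\sigma$ on an open subset of $Y$, and
a seminorm $h''$ on an open subset of some finite cover $Z''$ of $Z$.

Choose a finite Galois extension of $k$ that contains $\C(Z')$ and $\C(Z'')$
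and over which $\phi$ is defined. By Remark~\ref{rem:functorial}, the
pull-backs of $h_\sigma$ and $h''$ agree on an open subset of a model of this
field. Shrink all varieties so that the covers are finite and \'etale, and so
that $\pi$ is a smooth surjective morphism with connected fibers. Locally on
$Y$, the seminorm $h_\sigma$ is then the pull-back of a branch of $h''$. The
seminorm that it induces on $\Sym^\bullet T_{Z,\pi(y)}$ is locally constant,
hence constant, as $y$ moves in a fiber of $\pi$. This defines $h$, and proves
(1) and (2).

On each general fiber of $f$, H\"older's inequality reads
$$
\int|\sigma|^{2/N}\leq\prod_{i=1}^s\Bigl(\int|\sigma_i|^{2/N_1}\Bigr)^{1/s}.
$$
Up to a constant, each integral on the right is a value of
$h_{\sigma_1}(1)^2$ at a point of $Z'$ over $\pi(y)$. So \eqref{eq:sigma1}
implies (3).
\end{proof}

\section{Proof of Theorem~\ref*{thm:main}}

\subsection{The pair $(Z,\Delta_Z)$ is of general type}

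Let $\sigma$, $A$ and $h$ be as in Proposition~\ref{prop:descent}. We check
the hypotheses of Proposition~\ref{prop:det} for a prime divisor $Q\subset Z$,
with any coordinates $z_1,\dots,z_p$ along $Q$.

\subsubsection{Case: $\delta_Q=1$}

Take all $b_j=0$, so that \eqref{eq:hyp1} is trivial. Over a general point of
$Q$, the vector fields $z_1\partial_1,\partial_2,\dots,\partial_p$ lift to any
normal finite cover, and the lifts are tangent to the preimage of $Q$. So
\eqref{eq:hyp2} follows from Lemma~\ref{lem:hodge}(2) and
Proposition~\ref{prop:descent}(3).

\subsubsection{Case: $\delta_Q<1$}

Choose $P$ attaining the maximum in \eqref{eq:base}. Then $\delta_P<1$, and
Corollary~\ref{cor:divisor} provides the order $o$ and numbers that we denote
$b_j^P$. Near a general point of $P$ there are analytic coordinates $y_i$ in
which $\pi$ is given by $z_1=y_1^{\mu_P}$ and $z_i=y_i$ for $2\leq i\leq p$.
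Proposition~\ref{prop:descent} shows that $o\geq\mu_Pa_Q$.

The vector field $z_1\partial/\partial z_1$ lifts to
$\mu_P^{-1}y_1\partial/\partial y_1$, which vanishes along $P$. For $i\geq2$,
the field $\partial/\partial z_i$ lifts to $\partial/\partial y_i$, which is
tangent to $P$. Corollary~\ref{cor:divisor} and Lemma~\ref{lem:hodge}(2) give
$$
h\bigl((z_1\partial_1)^j\cdot u\bigr)\lesssim|y_1|^{\,o+b_j^P}
\lesssim|z_1|^{\,a_Q+b_j^P/\mu_P}.
$$
This holds near the image of every point of a dense Zariski open subset of
$P$, and hence near every point of a dense Zariski open subset of $Q$. It is
\eqref{eq:hyp2} for $b_j:=b_j^P/\mu_P$. Since
$1-\delta_Q=(1-\delta_P)/\mu_P$, these numbers satisfy \eqref{eq:hyp1}.

\medskip

Proposition~\ref{prop:det} now yields a tensor $\tau$ such that
$\Div_{\Delta_Z}\tau$ is big. By Corollary~\ref{cor:CP}(1), the divisor
$K_Z+\Delta_Z$ is big.

\subsection{End of proof}

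Let $\eta_Z$ be a non-zero rational $p$-form on $Z$, and set
$\eta:=\pi^*\eta_Z$. The divisor $D:=\Div_{\Delta_Z}\eta_Z$ represents
$K_Z+\Delta_Z$. Since $\pi$ is defined in codimension one, $\pi^*D$ makes
sense. We claim that $\Div_\Delta\eta\geq\pi^*D$.

If $P$ dominates $Z$, then $\eta$ is regular at the generic point of $P$, and
$P$ does not occur in $\pi^*D$. Otherwise $P$ dominates a prime divisor $Q$.
Write
$$
\eta_Z=(\text{unit})\cdot z_1^m\cdot\frac{dz_1}{z_1}\wedge dz_2\wedge\dots
\wedge dz_p,
$$
so that $Q$ has coefficient $m-(1-\delta_Q)$ in $D$. The form
$y_1^{-m\mu_P}\eta$ has at most a logarithmic pole along $P$. With
\eqref{eq:base}, we obtain
$$
\ord_P^\Delta\eta\geq m\mu_P-(1-\delta_P)\geq\mu_P\bigl(m-(1-\delta_Q)\bigr).
$$
This proves the claim. Sections of multiples of the big divisor $D$ thus pull
back to sections of the same multiples of $\Div_\Delta\eta$, and
$\kappa(\Div_\Delta\eta)\geq\dim Z=p$. In particular, $(Y,\Delta)$ is not
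special. \qed

\end{document}
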